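# Double exponential growth without symmetry for the two-dimensional Euler equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove double exponential growth of the vorticity gradient, for all large times, with no symmetry of the domain or of the data. The velocity is bounded, and the vorticity is smooth and compactly supported. In a junction of at least five channels, of arbitrary shape, every initial vorticity that does not vanish at one specified boundary point produces such growth once a suitable through-flow is strong enough. In particular, the growth occurs on an open set of data. We also prove that it occurs in the exterior of every smooth obstacle in a uniform stream.

## 1. Introduction

We study
$$\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\psi=(\partial_2\psi,-\partial_1\psi),\qquad \Delta\psi=\omega,\qquad u\cdot n|_{\partial\Omega}=0 .$$
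The vorticity gradient grows at most double exponentially. We measure its growth by
$$\Gamma=\liminf_{t\to\infty}\frac1t\log\log\big(3+\|\nabla\omega(t)\|_{L^\infty}\big).$$

### Previous results

Kiselev and Šverák [10] constructed a solution with $\Gamma>0$ in the disk, and Xu [12] extended this to bounded domains with an axis of symmetry. Zlatoš [13] proved that $\Gamma\le\frac2\pi\|\omega_0\|_\infty$, and attained this rate on the half-plane and on domains with an axis of symmetry crossing the boundary. Cao, Fan and Qin [2] treated the hemisphere. All these solutions are odd under a reflection. Chen and Zhang [4] obtained $\Gamma>0$ on $\mathbb R^2$ for a specially built solution with non-integrable vorticity and unbounded velocity.

For open or generic sets of data, the known growth is far slower. It is linear in [11, 5], superlinear for an open set on the torus in [7], and unbounded, with no rate, for a dense $G_\delta$ set in [1].

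Kiselev and Šverák asked whether double exponential growth occurs in an arbitrary smooth domain, and suggested that it should be fairly common in domains with boundary. Xu asked how generic it is. We answer the first question for exterior domains, and exhibit a setting in which the growth is typical.

### Results

We consider two classes of domains with $C^\infty$ boundary.

- **(J)** A *junction with $N$ ends* is a simply connected domain which, outside a compact set, consists of $N$ disjoint straight half-strips.
- **(E)** An *exterior domain* is the exterior of a Jordan curve.

Boundary components are called walls. The velocity is
$$u=Uu_*+K[\omega],\qquad U>0 .$$
Here $u_*$ is the steady potential flow of §2.1. The field $K[\omega]$ is the decaying tangent field with vorticity $\omega$, with zero flux through each end in case (J) and zero circulation around the obstacle in case (E).

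Every $\omega_0\in C_c^\infty(\overline\Omega)$ generates a unique global smooth solution. See [9] for (E). In case (J) the classical proof for bounded domains [8] applies, since $K$ satisfies (1) below and uniform local elliptic estimates.

**Theorem 1.** *Let $\Omega$ be any junction with $N\ge5$ ends, and let $R\in\partial\Omega$ be the stagnation point of $u_*$ specified in §2.1. For each compact $S\subset\overline\Omega$ there is $C$ such that, for every smooth $\omega_0$ supported in $S$ and every $U\ge C\|\omega_0\|_{C^1}$,*
$$\Gamma\ \ge\ \frac{|\omega_0(R)|}{\pi}-\frac{C\|\omega_0\|_{C^1}^2}{U}.$$

Thus every datum outside the hyperplane $\omega_0(R)=0$ grows double exponentially for all large $U$.

At fixed $U$, the growth holds on a $C^1$-open set of data supported in $S$. This set contains all small data outside a cusp $|\omega_0(R)|\lesssim\|\omega_0\|_{C^1}^2$. In any finite-dimensional space of data not contained in the hyperplane, it fills a fraction $1-O(\varepsilon)$ of the ball of radius $\varepsilon$.

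**Theorem 2.** *Let $\Omega$ be any exterior domain, with $u_*\to(1,0)$ at infinity. There are $\omega_0\in C_c^\infty(\overline\Omega)$ with $\int\omega_0=0$, and $c>0$, such that $\Gamma\ge c$ for all sufficiently large $U$.*

By scaling, one may instead fix any $U>0$ and use small multiples of $\omega_0$. In the frame where the fluid is at rest at infinity, these are finite-energy flows around a uniformly moving body.

All derivatives of $u_*$ are bounded, so passive transport by $u_*$ gives at most exponential growth. The growth in both theorems is therefore nonlinear.

We do not settle the case of a bounded domain without symmetry: we use that vorticity swept downstream never returns (Lemma 1). Nor do we claim density at fixed $U$ in Theorem 1, or openness in Theorem 2.

### The mechanism

In [10, 12, 13], symmetry makes every scale contribute to the strain at a stagnation point with the correct sign. Without symmetry, an unbounded number of scales might contribute with the wrong sign.

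We show that a repelling stagnation point $R$ coats the wall with an exponentially thin layer of vorticity, whose value at the wall is nearly $\omega_0(R)$ (§3). The layer is carried to an attracting point $A$. The main step (§4) shows that it stays ordered until it turns at $A$, although the journey takes longer and longer. Hence only a bounded number of scales carry uncontrolled strain. The smaller scales are filled with fluid of known vorticity, and the barrier argument of [10] can be run there.

## 2. Preliminaries

Replacing $\omega(t)$ by $U^{-1}\omega(t/U)$, we assume $U=1$. Put
$$m=\|\omega_0\|_\infty\le\varepsilon=\|\omega_0\|_{C^1}.$$
Throughout, $\varepsilon$ is small, and constants depend only on $\Omega$, $u_*$ and $S$. A particle is *vortical* if it carries nonzero vorticity.

We have
$$\|K[\omega]\|_\infty\le C(\|\omega\|_{L^1}+\|\omega\|_{L^4})\le Cm. \tag{1}$$
In case (E) this follows from the conformal formula for the kernel. In case (J) it follows from the Poincaré inequality and local $W^{2,4}$ estimates. Also $\|\nabla u\|_\infty\le C+C\|\omega\|_{C^1}$, so $\|\omega(t)\|_{C^1}=O(\varepsilon)$ on any fixed time interval.

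### 2.1. The potential flows

Write $u_*=\nabla\varphi=\nabla^\perp\psi_*$, where $F=\varphi+i\psi_*$ is holomorphic.

In case (E), let $\Phi$ map $\Omega$ conformally onto $\{|\Phi|>1\}$, with $\Phi(z)\sim z/\lambda$ at infinity and $\lambda>0$. Set $F=\lambda(\Phi+1/\Phi)$. The stagnation points are $R=\Phi^{-1}(-1)$ and $A=\Phi^{-1}(1)$.

In case (J), map $\Omega$ conformally onto the upper half-plane, with the ends going to real points $b_1<\dots<b_N$. In that variable $\zeta$, set
$$\frac{dF}{d\zeta}=\pm\frac{\prod_{k=1}^{N-2}(\zeta-s_k)}{\prod_{j=1}^N(\zeta-b_j)} .$$
Here $s_1<s_2<s_3$ lie in $(b_1,b_2)$, and any remaining $s_k$ are distinct points of $(b_2,b_3)$. Let $A_1,R,A_2$ correspond to $s_1,s_2,s_3$. Choose the sign so that the flow along the wall runs from $R$ to $A_1$ and $A_2$. The residues are real and nonzero. Hence $u_*$ is tangent to the walls, tends to a nonzero constant in each end, and $\psi_*$ takes different values on adjacent walls.

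In both cases $|u_*|\ge c$ outside a compact set, and the stagnation points are finitely many nondegenerate saddles on the boundary. We call them attracting or repelling according to the flow along the wall. From each attracting point one streamline, its *wake*, leaves into the fluid. Only points of walls and wakes have backward orbits tending to a stagnation point.

Normalize $\psi=\psi_*=0$ on the wall containing $R$. Let $I$ be a compact arc of this wall whose only stagnation point is $R$. Then a neighborhood of $I$ meets no wake. Indeed, $\psi_*$ is a nonzero constant on wakes from other walls, and $\varphi>\varphi(R)$ on wakes from this wall. Near $I$, the set $\{\psi_*=0\}$ consists of the wall and the streamline arriving at $R$, on which $\varphi\le\varphi(R)$.

**Lemma 1.** *Let $S'\subset\overline\Omega$ be compact, and suppose that no backward $u_*$-orbit from $S'$ tends to a stagnation point. There is $T$ such that, for small $\varepsilon$, $\omega(t)=0$ on $S'$ for all $t\ge T$.*

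*Proof.* Choose $L$ so that $\{\varphi\le-L\}$ misses $S$ and $|u_*|\ge c$ there. By (1), $u\cdot\nabla\varphi>0$ on this set. So no particle enters it, and $\omega$ vanishes there for all time.

Along a backward $u_*$-orbit, $\varphi$ decreases at rate $|u_*|^2$. If $\varphi$ stayed bounded, the orbit would tend to a stagnation point. By compactness, there is $T$ such that all backward orbits from $S'$ lie in $\{\varphi<-L-1\}$ after time $T$. By (1) and Gronwall's inequality, true backward trajectories stay within $O(\varepsilon)$ of these orbits for time $T$. ∎

### 2.2. Boundary charts

In a conformal boundary chart $Z=(x,y)$, $y\ge0$, with smooth Jacobian $J>0$, particles move with velocity
$$w=J^{-1}\nabla^\perp\psi,\qquad \Delta\psi=J\omega ,$$
and the measure $J\,dx\,dy$ is preserved. We write $w_*=J^{-1}\nabla^\perp\psi_*$.

Let $G(Z,Z')=\frac1{2\pi}\log\frac{|Z-Z'|}{|Z-\bar Z'|}$ be the half-plane Green function, and let $G[f]$ be the potential of $f$. Then
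$$|\nabla^kG|\le \frac{C}{|Z-Z'|^{k}}\quad(1\le k\le3),\qquad |\nabla G|=\frac{y'}{\pi|Z-Z'||Z-\bar Z'|},\qquad \partial_xG=\frac{2(x-x')yy'}{\pi|Z-Z'|^2|Z-\bar Z'|^2}. \tag{2}$$
Splitting at $|Z-Z'|=d$ gives
$$\int_{0<y'<d}|\nabla G|\,dZ'\le Cd. \tag{3}$$
Let $B$ be a rectangle or half-disk based on the wall. Then $\psi-\psi_*-G[J\omega1_B]$ is harmonic in $B$, vanishes on the wall, and has gradient $O(m)$. By reflection, all its derivatives are $O(m)$ on any smaller such region.

### 2.3. The strain at an attracting point

Let $A$ be the attracting point in case (E), or one of $A_1,A_2$ in case (J). Taking a square root of $F(A)-F$, we get a chart with
$$A=0,\qquad J(0)=1,\qquad \psi_*=-Mxy,\qquad M>0.$$
Let $(a(t),0)$ be the particle starting at $A$. Then $|a(t)|\le C\sup_t\|K[\omega]\|_\infty\le Cm$.

Near $A$ we use the moving coordinates $\xi=x-a(t)$, $Z=(\xi,y)$ and $r=|Z|$. We write $B_r$ for the half-disk of radius $r$. With $r_0$ small and fixed, define
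$$\Lambda(r,t)=M+\frac2\pi\int_{r<|Z'|<r_0}\frac{\xi'y'}{|Z'|^4}\,\omega\,dZ' ,\qquad\text{so that}\qquad |r\partial_r\Lambda|\le Cm. \tag{4}$$
The next lemma is the key lemma of [10, 12] without symmetry; compare [6, 13].

**Lemma 2.** *For $r\le r_0/4$, particles satisfy*
$$\dot Z=(\Lambda(r,t)+b)(-\xi,y)+O(mr),\qquad |b|\le Cr .$$

*Proof.* Let $|f|\le1$ be supported in $B_{r_0}$. Then
$$\nabla^\perp G[f](Z)-\nabla^\perp G[f](0)=\Big(\frac2\pi\int_{|Z'|>r}\frac{\xi'y'}{|Z'|^4}f\,dZ'\Big)(-\xi,y)+O(r). \tag{5}$$
Indeed, $|Z'|<2r$ contributes $O(r)$. For $|Z'|>2r$, expand $\nabla G$ at $Z=0$. The Hessian there has zero diagonal and off-diagonal entry $-\frac2\pi\xi'y'|Z'|^{-4}$. The remainder is $O(r^2|Z'|^{-3})$.

Apply (5) to $J\omega1_{B_{r_0}}$. The harmonic remainder and the variation of $J$ cost $O(mr)$. Finally, $w_*=J^{-1}M(-x,y)$ contributes $(M+b)(-\xi,y)+O(mr)$, where $b=M\big(J^{-1}(a+\xi,y)-J^{-1}(a,0)\big)$. ∎

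Let $M'>0$ be the expansion rate of $u_*$ along the wall at $R$. Set
$$c_1=\frac{MM'}{2M+M'}<M,\qquad g=\frac{M-c_1}{4}.$$
Fix $\delta\le r_0/20$ so small that $|b|\le g/2$ for $r\le5\delta$, and that the only wake in $B_{10\delta}$ is the line $x=0$. One more smallness condition on $\delta$, depending only on $u_*$, appears in §4.

By Lemma 2 there is $C_0>1$ such that, whenever $0<r\le5\delta$ and $\Lambda(r,t)\ge M/2$,
$$y\ge C_0\varepsilon|\xi|\ \Rightarrow\ \dot y\ge \tfrac M4y,\qquad\qquad |\xi|\ge C_0\varepsilon y\ \Rightarrow\ \tfrac{d}{dt}|\xi|\le-\tfrac M4|\xi|. \tag{6}$$

## 3. The layer created at the repelling point

In this section we use a fixed chart along the wall with $R=0$. The proof uses regularity in the tangential direction only, in the spirit of striated regularity [3].

**Proposition 3.** *Let $I$ be a compact wall arc containing $R$. Let $\tilde I=[x_-,x_+]$ contain $I$ in its interior and have no stagnation point other than $R$. There are constants $y_0,T$ and, for each solution, a positive function $D\in C^1([T,\infty))$, with $D(T)$ independent of the solution and*
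$$\dot D/D=-M'+O(\varepsilon),$$
*such that the following hold on $I\times[0,y_0]$ for $t\ge T$.*

1. *$\omega=0$ for $y\ge D(t)$.*
2. *$|\partial_x\omega|\le C\varepsilon$ and $|\partial_y\omega|\le C\varepsilon/D(t)$.*
3. *$|\omega(x,0,t)-\omega_0(R)|\le C\varepsilon(\varepsilon+e^{-ct})$.*
4. *A particle at height $O(\varepsilon D(t))$ at time $t$ started within distance $O(\varepsilon)$ of $\tilde I$.*

*Proof.* Let $V(x)=w_{*1}(x,0)$. Then $V'(0)=M'$ and $xV(x)\ge cx^2$ on $\tilde I$. A wall particle in $\tilde I$ satisfies $\frac d{dt}|x|\ge c|x|-C\varepsilon$. Hence $|x(0)|\le C(\varepsilon+e^{-ct})$, which proves item 3.

**Setup.** Choose $y_0$ so that a neighborhood of $B=\tilde I\times[0,2y_0]$ meets no wake. Choose a smooth weight $0\le h\le1$ on $\tilde I$ which equals $1$ near $0$, is positive in the interior, has simple zeros at $x_\pm$, and satisfies
$$xh'\le0,\qquad -V'+Vh'/h\le-c/h. \tag{7}$$
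For this it suffices to make $|h'|/h$ large outside a neighborhood of $0$ on which $V'\ge M'/2$.

We will choose large constants $K_1,K_2$ and then a small constant $d_0$. Until the last paragraph of this proof, $C$ and $c$ do not depend on these three. The symbol $\vartheta$ denotes any quantity bounded by $C(K_1,K_2,d_0)\varepsilon$.

Lemma 1 gives $T$ such that $\omega=0$ on $\tilde I\times[d_0,2y_0]$ for $t\ge T$. Put $\varepsilon_1=\varepsilon+\|\nabla\omega(T)\|_{L^\infty(B)}$, which is of size $\vartheta$. The flow leaves $B$ through the lower parts of its vertical sides. So every vortical particle in $B$ has been in $B$ since time $T$.

Write $\psi=\bar\psi+\psi^\sharp$ with $\psi^\sharp=G[J\omega1_B]$, and correspondingly $w=\bar w+w^\sharp$. Apply (2) to the vorticity outside $B$ in a slightly larger rectangle. This gives, for $y\le y_0$,
$$|\bar w-w_*|\le C\varepsilon,\qquad |\nabla(\bar w-w_*)|\le C\varepsilon h^{-1/2},\qquad |\nabla^2(\bar w-w_*)|\le C\varepsilon h^{-1}. \tag{8}$$

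The equation $\dot\chi=\bar w_1(\chi,0,t)$ has a backward invariant interval $|\chi|\le C\varepsilon$. By compactness, it has a solution in this interval for all $t\ge T$. Define
$$D(t)=d_0\exp\int_T^t\partial_y\bar w_2(\chi(s),0,s)\,ds,\qquad D_1=K_1D,\qquad q=|x-\chi(t)| .$$

**Bootstrap.** Assume that on some interval $[T,T_1]$ we have, in $B$,
$$\omega=0\ \text{ for }y\ge D_1,\qquad h|\partial_x\omega|\le K_2\varepsilon_1 . \tag{9}$$
This holds at time $T$. We claim that
$$|\nabla\psi^\sharp|\le\vartheta D,\qquad |\nabla\partial_x\psi^\sharp|\le\vartheta D/h. \tag{10}$$
The first bound is (3). For the second, split $J\omega1_B$ by a smooth cutoff to $|x'-x|\le ch(x)$. In the near part, move $\partial_x$ onto the density and use (3) and (9). In the far part, use $|\nabla^2G|\le C|x-x'|^{-2}$.

Combine (8), (10) and $\psi^\sharp_{yy}=J\omega-\psi^\sharp_{xx}$, and recall that $\bar w_2$ and $w_2^\sharp$ vanish on the wall. For $y\le D_1$ we obtain
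$$\begin{aligned}
&w_1=V+O(D_1+\vartheta), &&\partial_xw_1=V'+O(D_1+\vartheta/h),\\
&\partial_yw_1=O(1/h), &&\partial_xw_2=O(D_1/h),\\
&\partial_yw_2=\dot D/D+O(q+D_1+\vartheta q/h),\quad &&w_2=\big(\dot D/D+O(qh^{-1/2}+D_1)\big)y+O(\vartheta qD).
\end{aligned} \tag{11}$$
To check the last line, treat two regions separately. Near $x=0$ we have $h=1$ and $\bar w$ is bounded in $C^2$. Elsewhere $q\ge c$.

**Heights.** Take $K_1d_0$ small. Along a trajectory segment in $B\cap\{y\le D_1\}$ we have $\dot q\ge cq-CD_1$, and the horizontal speed is bounded below away from $x=0$. Hence
$$\int(qh^{-1/2}+D_1)\,dt\le C. \tag{12}$$
By (11), the ratio $\sigma=y/D$ satisfies
$$\sigma(t')\le C_*(\sigma(t'')+\vartheta) \tag{13}$$
for any two times $t',t''$ on the segment. Here $C_*\ge1$ is independent of $K_1,K_2,d_0$. Vortical particles have $\sigma(T)\le1$. So $K_1=4C_*$ improves the first part of (9).

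**Gradients.** Along such a segment put $P_1=h|\partial_x\omega|$ and $P_2=hD|\partial_y\omega|$. Differentiating the transport equation and using (7) and (11),
$$\dot P_1\le h^{-1}(-cP_1+CK_1P_2).$$
Next, $\dot h\le0$ everywhere and $\dot h\le-c$ near $x_\pm$. Thus, for a small constant $h_0$,
$$\dot P_2\le C(q+D_1)P_2+CDP_1\quad\text{if }h\ge h_0,\qquad \dot P_2\le h^{-1}(-cP_2+CDP_1)\quad\text{if }h<h_0 .$$
A particle that reaches $\{h<h_0\}$ stays there until it leaves $B$. With (12) and $\int D\,dt\le Cd_0$, we get
$$\sup P_1\le\varepsilon_1+CK_1\sup P_2,\qquad \sup P_2\le C(\varepsilon_1+d_0\sup P_1).$$
For small $d_0$ this gives $P_1+P_2\le CK_1\varepsilon_1$. Taking $K_2$ to be a large multiple of $K_1$ improves the second part of (9). So (9) holds for all $t\ge T$.

Items 1 and 2 follow on replacing $D$ by $D_1$. For item 4, apply (13) backward in time. The particle stays in $B$ back to time $T$, when its height is $O(\varepsilon)$. Since $\tilde I$ is backward invariant under $u_*$, Gronwall's inequality on $[0,T]$ finishes the proof. ∎

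## 4. The layer at the attracting point

We return to the coordinates of §2.3. A side of $A$ is *fed* if the wall on that side comes from $R$, and *clean* if it comes from infinity. In case (E) both sides are fed. In case (J) one side is fed and one is clean.

Apply Proposition 3 to an arc reaching $|x|=\delta/4$ on each fed side. A conformal change of boundary chart preserves items 1 and 2 up to constants, since $\partial_x$ becomes $O(1)\partial_x+O(y)\partial_y$. Apply Lemma 1 on the clean side, and away from the wall on the fed sides.

After multiplying $D$ by a constant, we obtain a time $t_0\le C$ with $D(t_0)=\delta/32$ such that, for $t\ge t_0$,
$$\omega=0\ \text{ for }y\ge D,\qquad|\partial_x\omega|\le C\varepsilon,\qquad|\partial_y\omega|\le C\varepsilon/D\qquad\text{on } E, \tag{14}$$
where $E=\{\delta/2\le|\xi|\le3\delta,\ y\le|\xi|\}$. On a clean side, $\omega=0$ in $E$. Let $Q=\{|\xi|\le\delta,\ y\le\delta\}$.

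**Proposition 4.** *There is a function $\ell$ with $\ell(t_0)=\delta$ and $\dot\ell/\ell=-c_1+O(\varepsilon)$ such that the following hold for $t\ge t_0$.*

*(a) $|\Lambda(r,t)-M|\le C\varepsilon\log(1/\varepsilon)$ for $\varepsilon^2\ell(t)\le r\le5\delta$.*

*(b) Consider a particle with $|Z(t)|\le\varepsilon\ell(t)$. Either it has stayed in $Q$ since $t_0$ and had height $O(\varepsilon)$ at time $t_0$, or it last entered $Q$ at a time $s\ge t_0$, through $|\xi|=\delta$, at height $O(\varepsilon D(s))$.*

*Proof.* Now let $\psi^\sharp=G[J\omega1_{B_{3\delta}}]$ and $\bar\psi=\psi-\psi^\sharp$, with $w=\bar w+w^\sharp$ as before. On $B_{2\delta}$ we have $\bar w-w_*=O(\varepsilon)$ in $C^2$. In the moving coordinates define
$$\mu(\xi,t)=-\frac{\bar w_1(\xi,0,t)-\bar w_1(0,0,t)}{\xi},\qquad \nu(\xi,t)=\partial_y\bar w_2(\xi,0,t).$$
These are Lipschitz in $\xi$, with a constant independent of $\delta$ once $\varepsilon$ is small. Their values $\mu_0(t),\nu_0(t)$ at $\xi=0$ equal $M+O(\varepsilon)$. Extend $\mu_0$, $\nu_0$ and $\dot D/D$ continuously by constants to $t<t_0$.

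Define the model thickness $d(r,t)$, for $0<r\le\delta$, by
$$d=D(s)\exp\int_s^t\nu_0\qquad\text{when}\qquad r=\delta\exp\Big(-\int_s^t\mu_0\Big).$$
Then
$$\partial_td-\mu_0r\partial_rd=\nu_0d,\qquad r\partial_r\log d=-1-M'/M+O(\varepsilon). \tag{15}$$
Define $\ell(t)$ by $d(\ell,t)=\ell/32$. By (15), $\partial_t\log d=-M'+O(\varepsilon)$, and therefore $\dot\ell/\ell=-c_1+O(\varepsilon)$. Also $d(r,t)\le\ell^2/(32r)$ for $r\ge\ell$. Put
$$\eta(r,t)=(\ell/r)^{1/32},\qquad W=\{\ell\le|\xi|\le\delta,\ y\le|\xi|\},\qquad W'=\{\ell\le|\xi|\le\delta,\ y\le8d\}.$$
Unless an argument is shown, $d$ and $\eta$ are evaluated at $(|\xi|,t)$. In $W'$ we have $y/|\xi|\le\eta/4$.

Assume that on some interval starting at $t_0$,
$$\begin{gathered}|\Lambda(r,t)-M|\le\sqrt\varepsilon\quad\text{for }\ell\le r\le5\delta,\\ |w_1^\sharp(Z)-w_1^\sharp(0)|\le\sqrt\varepsilon\,\eta|\xi|,\qquad|w_2^\sharp(Z)|\le\sqrt\varepsilon\,\eta d\qquad\text{on }W'.\end{gathered} \tag{16}$$
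At time $t_0$ these bounds hold with $C\varepsilon$ in place of $\sqrt\varepsilon$. We show that the same improvement holds on the whole interval.

**Step 1: trajectories.** In $W$, Lemma 2 gives $\dot\xi/\xi\le-M+g$. So $|\xi|/\ell$ decreases at exponential rate at least $2g$. By (6), the diagonals $y=|\xi|$ are crossed only outward from $W$. Hence every particle in $W$ entered through $|\xi|=\delta$ at a time $s\ge t_0$, and
$$\int_s^t|\xi|\,dt'\le 2\delta/M,\qquad \int_s^t\eta\,dt'\le C\eta(|\xi(t)|,t). \tag{17}$$

Since $\partial_y\bar w_1=O(|\xi|+\varepsilon)$, in $W'$ we have
$$\dot\xi/\xi=-\mu(\xi,t)+O\big((|\xi|+\sqrt\varepsilon)\eta\big),\qquad \dot y=\big(\nu(\xi,t)+O(|\xi|\eta)\big)y+O(\sqrt\varepsilon\,\eta d). \tag{18}$$
By (15), the ratio $\sigma=y/d$ obeys $\dot\sigma=O(|\xi|)\sigma+O(\sqrt\varepsilon\,\eta)$. The first constant here is independent of $\delta$. So if $\delta$ was chosen small, (17) gives
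$$\sigma(t')\le\tfrac32\sigma(t'')+C\sqrt\varepsilon \tag{19}$$
for any two times during a stay in $W'$. This has two consequences.

- Vortical particles enter $W$ with $\sigma\le1$, so they have $\sigma\le2$ throughout $W$.
- Any particle in $W$ with $\sigma\le4$ has been in $W'$ since it entered $W$.

**Step 2: area.** We claim that
$$|\{\omega(t)\ne0\}\cap B_r|\le Cr^2\eta(r,t)^2\qquad\text{for }\ell\le r\le3\delta. \tag{20}$$
We may assume $r\ge9\ell$. By Step 1 and (14), the vortical set in $B_r$ outside the cone $\mathcal C=\{y\ge\max(|\xi|,\ell)\}$ has area at most $C\ell^2\log(r/\ell)$.

Let $\tau=\log(r/\ell)/(8M)$. Since $9\le r/\ell\le3e^{M(t-t_0)}$, we have $\tau\le t-t_0$. Follow a vortical particle of $\mathcal C\cap B_r$ backward for time $\tau$.

If it stays in $\mathcal C$, then (6) gives $|Z(t-\tau)|\le2re^{-M\tau/4}=2r\eta(r,t)$.

Otherwise it leaves $\mathcal C$ at a point with $y=\ell$, because there is no vorticity on the diagonals for $\ell\le|\xi|\le3\delta$. At that moment $|Z|\le2\ell(t-\tau)$. Outside $B_\ell$ the speed is at most $2M|Z|$. Hence
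$$|Z(t-\tau)|\le2\ell(t-\tau)e^{2M\tau}\le2\ell(t)e^{3M\tau}\le2r\eta(r,t).$$
In both cases the particle comes from a half-disk of radius $2r\eta(r,t)$. Incompressibility gives (20).

**Step 3: tangential regularity.** Let $(\xi,y)$ and $(\xi',y)$ lie in $W\cup E$, with $\frac12\le\xi'/\xi\le2$. We claim that
$$|\omega(\xi,y,t)-\omega(\xi',y,t)|\le C\varepsilon\Delta_0,\qquad \Delta_0=|\log(\xi/\xi')|+\eta(|\xi|,t). \tag{21}$$
If both points lie in $E$, this follows from (14). Otherwise both lie in $W$. We may assume that $\Delta_0$ is below a small constant and that one point is vortical. Then both points have $\sigma\le4$.

Follow the two particles $(\xi,y)$ and $(\xi',y')$ backward until the time $s$ at which one of them reaches $|\xi|=\delta$. Both stay in $W'$. Put $X=|\log(\xi/\xi')|$ and $Y=|y-y'|/d$. While $X\le\log2$, the values of $d$ and of $\eta$ at the two particles are comparable. So (15) and (18) give
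$$|\dot X|\le C|\xi|X+C\eta,\qquad |\dot Y|\le C(|\xi|+\eta)Y+C|\xi|X+C\eta .$$
By (17), $X+Y\le C\Delta_0<\log2$ on $[s,t]$. At time $s$ both particles lie in the same half of $E$, and $d\le CD(s)$. Now (14) gives (21).

**Step 4: improving (16).** Summing (20) over dyadic annuli gives $|\Lambda(r,t)-M|\le C\varepsilon$ for $r\ge\ell$.

Let $Z\in W'$ and write $\rho=|\xi|$. For any set $H$ we have $\int_H|Z-Z'|^{-1}dZ'\le C|H|^{1/2}$. So (2) and (20) give $|\nabla\psi^\sharp|\le C\varepsilon\eta$ and
$$|\nabla\psi^\sharp(Z)-\nabla\psi^\sharp(0)|\le C\varepsilon\rho\eta+C\rho\int_{2\rho<|Z'|<3\delta}\frac{|\omega|}{|Z'|^2}\,dZ'\le C\varepsilon\rho\eta .$$
Thus $|w^\sharp(Z)-w^\sharp(0)|\le C\varepsilon\rho\eta$. This improves the bound on $w_1^\sharp$. It also improves the bound on $w_2^\sharp$ when $\rho\le2\ell$, since then $d\ge c\rho$.

Now let $\rho\ge2\ell$, and split $\partial_x\psi^\sharp(Z)$ using the box $H=\{|\xi'-\xi|\le\rho/2,\ y'\le\rho/2\}\subset W\cup E$.

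Outside $H$ we have $|\partial_xG|\le Cy(\rho+|Z'|)^{-2}$. By (20), this part contributes at most $C\varepsilon\eta d$.

Inside $H$ the vorticity is supported in $y'\le Cd$, and there
$$|\partial_xG|\le C\min\big(|Z-Z'|^{-1},\ d^2|\xi-\xi'|^{-3}\big).$$
The kernel is odd in $\xi'-\xi$, so we may subtract $(J\omega)(\xi,y')$ from the density. By (21), the contribution is at most
$$C\varepsilon\int_{y'\le Cd}|\partial_xG|\Big(\frac{|\xi-\xi'|}{\rho}+\eta\Big)dZ'\le C\varepsilon\Big(\frac{d^2}\rho+\eta d\Big)\le C\varepsilon\eta d .$$

By continuity, (16) holds for all $t\ge t_0$ with $C\varepsilon$ in place of $\sqrt\varepsilon$. The same is then true of (19). Part (a) follows from (4).

**Step 5: proof of (b).** By (a) and (6), particles enter $Q$ only through $|\xi|=\delta$. Also, a particle in
$$O(t)=\{y\ge C_0\varepsilon\max(|\xi|,\ell(t))\}$$
stays in $O$ for as long as it stays in $Q$. The set $O(t)$ is disjoint from $\{|Z|\le\varepsilon\ell(t)\}$. So the particle in (b) has avoided $O$ during its current stay in $Q$.

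If that stay includes $t_0$, its height at $t_0$ was at most $C_0\varepsilon\delta$. Otherwise the stay began in $W$ at a time $s$. The particle then left $W$ through $|\xi|=\ell$ at height below $C_0\varepsilon\ell$, that is, with $\sigma\le32C_0\varepsilon$. The improved form of (19) gives $\sigma(s)\le C\varepsilon$. ∎

## 5. Proof of Theorem 1

Let $v=\omega_0(R)$. By scaling, it suffices to prove $\Gamma\ge|v|/\pi-C\varepsilon^2$ when $U=1$ and $\varepsilon$ is small.

If $v>0$, take $A=A_1$, whose fed side is $\xi>0$. If $v<0$, take $A=A_2$, whose fed side is $\xi<0$. In either case $v\xi>0$ on the fed side. We write the proof for $v>0$; the other case is its mirror image.

Choose $s_*>t_0$ so large that $e^{-cs_*}\le\varepsilon$ in item 3 of Proposition 3. Define a barrier $\varrho$ by
$$\varrho(s_*)=\delta,\qquad \dot\varrho/\varrho=-\Lambda(\varrho,t)+g,$$
and let
$$\Sigma(t)=\{Z\in Q:\ |\xi|>\varrho(t),\ |\xi|>\sqrt\varepsilon\,y\}.$$
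By (4), $\varrho$ cannot reach zero in finite time. Assume that on some interval starting at $s_*$,
$$\Lambda(r,t)\ge M-2g\qquad\text{for }\varrho(t)\le r\le5\delta. \tag{22}$$
This holds strictly at $s_*$, and it makes $\varrho$ decrease.

By (6), no particle enters $\Sigma$ through its top or its slanted sides. On the sides $|\xi|=\varrho$ we have $\varrho\le r\le2\varrho/\sqrt\varepsilon$. There Lemma 2 and (4) give
$$\dot\xi/\xi\le-\Lambda(\varrho,t)+g/2+C\sqrt\varepsilon<\dot\varrho/\varrho,$$
so no particle enters through these sides either. Since $\Sigma(s_*)$ is empty, each particle of $\Sigma(t)$ entered $Q$ after time $s_*$, on the side where it now lies.

By Proposition 4(b), those with $|Z|\le\varepsilon\ell$ entered at height $O(\varepsilon D)$. Items 2 and 3 of Proposition 3, and the vanishing of $\omega$ on the clean side, now give
$$\omega=v1_{\{\xi>0\}}+O(\varepsilon^2)\qquad\text{on }\Sigma\cap B_{\varepsilon\ell}. \tag{23}$$

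Let $\varrho\le r\le\varepsilon\ell$. We estimate the part of the integral (4) over $r<|Z'|<\varepsilon\ell$.

- The function $v1_{\{\xi>0\}}$ contributes exactly $\frac v\pi\log(\varepsilon\ell/r)$.
- The error in (23) contributes $O(\varepsilon^2)\log(\varepsilon\ell/r)$.
- The cone $|\xi'|\le\sqrt\varepsilon\,y'$ also contributes an error $O(\varepsilon^2)\log(\varepsilon\ell/r)$, since the angular integral of $|\sin\theta\cos\theta|$ over it is at most $\varepsilon$.
- The strip $|\xi'|\le\varrho$ contributes an error $O(\varepsilon)$, since $r\ge\varrho$.

Put $k=v/\pi-C\varepsilon^2$ with $C$ large. If $k\le0$ there is nothing to prove, so assume $k>0$. Together with Proposition 4(a), we obtain
$$\Lambda(r,t)\ge M-g+k\log_+(\varepsilon\ell/r)\qquad\text{for }\varrho\le r\le5\delta .$$
This improves (22), which therefore holds for all $t\ge s_*$.

The function $n(t)=\log(\varepsilon\ell/\varrho)$ now satisfies
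$$\dot n\ge(-c_1-g)+(M-g+kn_+)-g=g+kn_+ .$$
Hence $\liminf_{t\to\infty}e^{-kt}n(t)>0$. For large $t$, the wall points $\xi=\pm2\varrho$ lie in $\Sigma\cap B_{\varepsilon\ell}$. By (23), their vorticities differ by at least $\pi k$. Therefore
$$\|\nabla\omega(t)\|_\infty\ge ck/\varrho(t)\ge ck\,e^{n(t)},$$
and $\Gamma\ge k$. ∎

## 6. Proof of Theorem 2

Here both sides of $A$ receive the same vorticity $v$, which produces no net strain. Instead we use its shear as a one-way valve, which keeps an additional patch of vorticity on one side of $A$.

**The data.** Fix a compact neighborhood $S$ of $\partial\Omega$ in $\overline\Omega$. Choose $\beta$ small, then $n_0$ large, then $p\ll\delta$ small. In the chart at $A$, let $0\le f_1\le1$ be smooth, supported in $\{x>0,\ |Z|<2p\}$, and equal to $1$ on
$$\{pe^{-n_0}\le x\le p,\ 0\le y\le x\}.$$
For small $p$, the support of $f_1$ misses the arc $\tilde I$ used in §4. Choose a smooth $f$ supported in $S$ such that
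$$|f|\le2,\qquad|\operatorname{supp}f|\le\beta^4,\qquad\textstyle\int f=0,\qquad f=1+\beta f_1\ \text{ near }\partial\Omega\cup\operatorname{supp}f_1 .$$

Let $\omega_0=vf$, with $v>0$ small depending on $f$. Then $v\le m\le2v$ and $\varepsilon=v\|f\|_{C^1}$. The constants below do not depend on $f$, $\beta$, $n_0$ or $p$. By (1),
$$\|K[\omega]\|_\infty+|a|\le C\beta v. \tag{24}$$
Write $L(t)=\varepsilon\ell(t)$.

**Step 1: the vorticity near $A$.** For $t\ge t_0$, apply Proposition 4(b) to a particle in $B_L$.

If it entered $Q$ after $t_0$, then by item 4 of Proposition 3 it started within $O(\varepsilon)$ of $\tilde I$. So it carries vorticity exactly $v$.

Otherwise it had height $O(\varepsilon)$ at $t_0$, and so started within $O(\varepsilon)$ of the wall. Its vorticity then lies in $[v,(1+\beta)v]$. If its vorticity exceeds $v$, it started in $\operatorname{supp}f_1$. Comparison with the flow of $u_*$ on $[0,t_0]$ then gives $\xi(t_0)>0$.

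In summary,
$$v\le\omega\le(1+\beta)v\qquad\text{in }B_L, \tag{25}$$
and every particle in $B_L$ with $\omega>v$ has stayed in $Q$ since $t_0$, when it had $\xi>0$.

**Step 2: the valve.** We claim that, for $t\ge t_0$,
$$\dot\xi=vy\,(1+O(\beta))>0\qquad\text{when }\xi=0,\ 0<y\le\beta L. \tag{26}$$
Let $J_0$ be the value of $J$ at $Z=0$. In $B_L$ write
$$\psi-\psi_*=\tfrac12J_0vy^2+G[(J\omega-J_0v)1_{B_L}]+H .$$
The function $H$ is harmonic and vanishes on the wall, so $H_{yy}=0$ there. Moreover $|\nabla^3H|\le Cv/L$ on $B_{L/2}$. For the vorticity outside $B_L$ this follows from (2), and for the term $J_0v(G[1_{B_L}]-y^2/2)$ it follows by scaling. Thus
$$H_y(0,y)-H_y(0,0)=O(vy^2/L)=O(\beta vy).$$

By (25), the density in the second term is $O(\beta v)$. By (5) at $\xi=0$, that term also contributes $O(\beta vy)$ to $\psi_y(0,y)-\psi_y(0,0)$. Since $\partial_y\psi_*$ does not depend on $y$,
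$$\psi_y(0,y)-\psi_y(0,0)=J_0vy+O(\beta vy).$$
Finally, $\psi_y(0,0)=O(\beta v)$ by (24), so the variation of $J^{-1}$ costs $O(\beta vy)$. This proves (26), and we fix $\beta$ accordingly.

It follows that no particle with $\omega>v$ lies in $B_{\beta L}\cap\{\xi<0\}$. By Step 1 and (26), such a particle would have crossed $\xi=0$ at a height above $\beta L$. By Proposition 4(a) and (6), it would then have remained in $\{y\ge|\xi|,\ y>\beta L\}$.

Therefore
$$\xi\,(\omega-v)\ge0\qquad\text{in }B_{\beta L}. \tag{27}$$
Constant vorticity on a half-annulus contributes nothing to (4). So (27) and Proposition 4(a) give $\Lambda(r,t)\ge M-g$ for all $0<r\le5\delta$ and $t\ge t_0$. The same bound holds for $t\le t_0$, because then $\|\omega\|_{C^1}=O(\varepsilon)$.

**Step 3: growth.** Following [10], define
$$\frac{\dot\varrho_\pm}{\varrho_\pm}=-\Lambda(\varrho_\pm,t)\mp C_1(v+\varrho_\pm),\qquad \varrho_+(0)=p,\quad\varrho_-(0)=pe^{-n_0},$$
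and let $n=\log(\varrho_+/\varrho_-)$. If $C_1$ is large, Lemma 2 and (6) show that no particle enters the trapezoid $\{\varrho_-\le\xi\le\varrho_+,\ y\le\xi\}$. So $\omega=(1+\beta)v$ there as long as $n>0$.

We have $\varrho_+\le pe^{-(M-g)t}$ and $\ell\ge\delta e^{-(c_1+g)t}$. Hence $\varrho_+\le\min(v,\beta L)$ for $t\ge t_1=C\log(1/v)$.

On $[0,t_1]$, (4) gives $\dot n\ge-Cv(n+1)-C\varrho_+$. Since $vt_1\to0$ as $v\to0$, and $\int\varrho_+\,dt\le Cp$, we get $n\ge n_0/2$ on this interval.

For $t\ge t_1$, use (27) and keep only the sector $\{\sqrt2\varrho_-<|Z|<\varrho_+,\ 0<y<\xi\}$, which lies in the trapezoid. This gives
$$\Lambda(\varrho_-,t)-\Lambda(\varrho_+,t)\ge\frac{\beta v}{2\pi}(n-1),\qquad\text{hence}\qquad \dot n\ge\frac{\beta v}{2\pi}\,n-C_2v .$$
Choose $n_0\ge8\pi C_2/\beta$. Then $n-2\pi C_2/\beta$ is positive at $t_1$ and grows at least like $e^{\beta vt/(2\pi)}$.

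The particle at $Z=0$ carries vorticity $v$, while $\omega=(1+\beta)v$ at $(\varrho_-,0)$. Thus
$$\|\nabla\omega(t)\|_\infty\ge c\beta v/\varrho_-(t)\ge c\beta v\,e^{n(t)},$$
and $\Gamma\ge\beta v/(2\pi)$. Undoing the scaling with $U=1/v$, the datum $f$ has $\Gamma\ge\beta/(2\pi)$ for all large $U$. ∎
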